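# Bergman completeness and punctured discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize Bergman completeness for bounded pseudoconvex domains in $\mathbb C^n$ whose complement satisfies a capacity density condition, which may degenerate along an algebraic hypersurface. Such a domain is incomplete exactly when it contains a punctured analytic disc, centered at a boundary point, along which the boundary distance is at least a power of the parameter. In particular, every bounded pseudoconvex Runge domain and every bounded pseudoconvex star-shaped domain is Bergman complete.

---

Throughout, $n\ge2$. We write $B(a,r)$ for balls in $\mathbb C^n$, $\mathbb B:=B(0,1)$, and $\triangle(\zeta,r)$ for discs in $\mathbb C$. The mean value of a function $\phi$ over a ball, a sphere or a disc $X$ is denoted by $M(\phi;X)$. Plurisubharmonic (psh) functions are not identically $-\infty$.

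For a bounded domain $D\subset\mathbb C^n$ put $\delta(z):=\operatorname{dist}(z,\mathbb C^n\setminus D)$, so that $\delta=0$ outside $D$. Let $L^2_h(D,\phi)$ be the space of $f\in\mathcal O(D)$ with $\int_D|f|^2e^{-\phi}<\infty$, and let $L_h^2(D):=L^2_h(D,0)$, with norm $\|\cdot\|$. The *Bergman kernel* $K_D(z)$ is the squared norm of the functional $f\mapsto f(z)$ on $L^2_h(D)$. The domain is *Bergman complete* if the Kähler metric with potential $\log K_D$ is complete. We refer to [Jar-Pfl] for background.

The problem of deciding which bounded pseudoconvex domains are Bergman complete goes back to Kobayashi [Kob]. He proved that $D$ is complete if every $p\in\partial D$ satisfies
$$
\lim_{D\ni z\to p}\frac{|f(z)|^2}{K_D(z)}=0\qquad\text{for all } f\in L_h^2(D).\tag{K}
$$
The following is known (see also [Chen 4]):

– bounded hyperconvex domains are Bergman complete ([Bło-Pfl], [Her]);

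– so are bounded pseudoconvex domains with continuous boundary ([Chen 1]), which have recently been shown to be hyperconvex ([Wang-Yang]);

– bounded pseudoconvex balanced domains, and certain Hartogs domains, are Bergman complete even when they are not hyperconvex ([Jar-Pfl-Zwo]);

– for pseudoconvex Reinhardt domains, completeness is equivalent to the absence of rational directions in a certain cone ([Zwo 1]);

– in the plane, divergence of $K_D$ at the boundary is sufficient for completeness ([Chen 2]), but neither this nor (K) is necessary ([Zwo 2]);

– bounded pseudoconvex Runge domains satisfy $K_D\ge c\,\delta^{-2}$ ([Chen 3]), but the Hartogs triangle shows that such an estimate does not imply completeness.

To our knowledge, geometric conditions that are both necessary and sufficient have been available for $n\ge2$ only for domains with symmetry. We give one that requires neither symmetry nor boundary regularity.

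Call $p\in\partial D$ a *puncture* of $D$ if there are a holomorphic germ $\gamma:(\mathbb C,0)\to(\mathbb C^n,p)$ and an integer $N$ such that
$$
\delta(\gamma(\zeta))\ge|\zeta|^N\qquad\text{for all small }\zeta.
$$
The origin is a puncture of the Hartogs triangle.

We say that $D$ has *thick complement* if there are a polynomial $h\not\equiv0$ and a constant $C_0$ such that
$$
\int_{B(b,r)}H^2\le C_0r^2\int_{B(b,r)}|\nabla H|^2\tag{T}
$$
for all real $H\in C_0^\infty(D)$, $b\in\partial D$ and $0<r<|h(b)|$. For constant $h$ this is the analytic form of the Newtonian capacity density condition (see [Maz]). It holds, for instance, if $B(b,r)\setminus D$ always has volume at least $cr^{2n}$. We shall see that all bounded pseudoconvex Runge, star-shaped and Reinhardt domains have thick complement.

Our main result (Theorem 8) is that *a bounded pseudoconvex domain with thick complement is Bergman complete if and only if it has no punctures*. For these domains (K) is also necessary. It follows (Corollary 9) that *every bounded pseudoconvex Runge domain is Bergman complete*, which extends to $\mathbb C^n$ the completeness of bounded simply connected plane domains.

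The proof studies a limit $u$ of pluricomplex Green functions whose poles tend to $p$. In [Bło-Pfl] and [Her] completeness comes from the vanishing of such limits; we do not show that $u=0$. Instead, Lemma 5 allows us to discard the part of $\{u<-t\}$ where $\log(1/\delta)$ is much larger than $t$. On the remaining part, psh singularities can be replaced by analytic ones. If $p$ is not a puncture, the mass of an analytic singularity can then be lowered by a definite amount (Lemma 7), and minimizing the mass gives (K).

Several tools are borrowed. Lemma 1 adapts Błocki's integration by parts [Bło], and energies of this type underlie the complex Sobolev space of [Din-Sib]. Lemma 2 is a cut-off argument of the kind used in [Guan-Zhou]. The auxiliary polynomial in Lemma 5 comes from the dimension count familiar from transcendence theory. We use Demailly's approximation [Dem 2] in the manner of [Bou-Fav-Jon].

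We normalize $(dd^c\log|z|)^n$ to be the unit mass at $0$, and recall some standard facts ([Bed-Tay], [Ceg], [Dem 1], [Kli]). Let $\Omega$ be a bounded hyperconvex domain. Its Green function $g_\Omega(\cdot,a)$ is continuous off $a$, vanishes on $\partial\Omega$, and has Monge–Ampère mass $1$. For an open or compact set $E\Subset\Omega$, let $\omega(E,\Omega)$ be the regularized relative extremal function, with values in $[-1,0]$. Its total Monge–Ampère mass is the Bedford–Taylor capacity $\operatorname{Cap}(E,\Omega)$. It is continuous if $E$ is a finite union of closed balls. If $w$ is a positive multiple of a Green function or of a relative extremal function, then
$$
\operatorname{Cap}(\{w<-s\},\Omega)\le s^{-n}\int_\Omega(dd^cw)^n,\qquad s>0.\tag{1}
$$

Let $E\subset E'$ be compact sets with continuous extremal functions $w\ge w'$, and put $S:=\sum_{k=0}^{n-1}(dd^cw)^k\wedge(dd^cw')^{n-1-k}$. Integration by parts gives $\int(-w)(dd^cw')^n\ge\int(-w)(dd^cw)^n$, and therefore
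$$
\int d(w-w')\wedge d^c(w-w')\wedge S\le\int(w-w')(dd^cw')^n\le\operatorname{Cap}(E',\Omega)-\operatorname{Cap}(E,\Omega).\tag{2}
$$

We begin with two general estimates.

**Lemma 1.** *Let $w'\le w$ be continuous psh functions on an open set $\Omega\subset\mathbb C^n$, and let $\varepsilon>0$. Assume that*
$$
H:=(w-w'-\varepsilon)_+^{(n+1)/2}
$$
*has compact support in $\Omega$, and put $I:=\int_\Omega(w-w')(dd^cw')^n$. If $\psi_1,\dots,\psi_{n-1}$ are continuous psh functions on $\Omega$ with values in $[-R,0]$, then*
$$
\int_\Omega dH\wedge d^cH\wedge dd^c\psi_1\wedge\dots\wedge dd^c\psi_{n-1}\le C_nR^{n-1}I.
$$

*Proof.* The function $\phi:=\max\{w-\varepsilon,w'\}-w'$ has compact support, and $dd^c\phi\ge-dd^cw'$. Let $S$ be a wedge product of $n-1$ currents chosen among $dd^cw'$ and the $dd^c\psi_i$. Then
$$
\frac{4n}{(n+1)^2}\int dH\wedge d^cH\wedge S=-\int\phi^n\,dd^c\phi\wedge S\le\int\phi^n\,dd^cw'\wedge S.
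$$
For $k\ge1$ we have $dd^c\phi^{k+1}\ge-(k+1)\phi^kdd^cw'$, so
$$
\int\phi^{k+1}dd^c\psi_i\wedge S=\int\psi_i\,dd^c\phi^{k+1}\wedge S\le(k+1)R\int\phi^k\,dd^cw'\wedge S.
$$
Apply the first inequality once and the second $n-1$ times. ∎

Fix a smooth function $\vartheta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$.

**Lemma 2.** *Let $\alpha,\beta\le0$ be psh on a bounded pseudoconvex domain $D$, let $0<q'<q$, and let $f\in L^2_h(D,q\beta)$. Then there is $\tilde f\in\mathcal O(D)$ with*
$$
\int_D|\tilde f-\vartheta(\alpha-\beta)f|^2e^{-q'\alpha}\le C_{q,q'}\int_{\{\alpha\le\beta-1\}}|f|^2e^{-q\beta}.
$$

**Corollary 3.** *With $D,q,q'$ as above, let $\phi_j,\phi\le0$ be psh, $\phi_j\to\phi$ in $L^1_{\rm loc}(D)$, and $f\in L^2_h(D,q\phi)$. Then there are $f_j\in\mathcal O(D)$ with $\|f_j-f\|\to0$ and $\sup_j\int_D|f_j|^2e^{-q'\phi_j}<\infty$.*

*Proof of Corollary 3.* Take $\alpha=\phi_j$ and $\beta=\phi$ in Lemma 2. By dominated convergence, the right-hand side tends to $0$ and $\vartheta(\phi_j-\phi)f\to f$ in $L^2(D)$. It remains to note that $\phi_j\ge\phi-2$ wherever $\vartheta(\phi_j-\phi)\ne0$. ∎

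*Proof of Lemma 2.* Suppose first that $\alpha$ and $\beta$ are smooth, and put $\Phi:=q'\alpha+(q-q')\log(e^\alpha+e^\beta)$. Then
$$
i\partial\bar\partial\Phi\ge(q-q')\frac{e^{\alpha+\beta}}{(e^\alpha+e^\beta)^2}\,i\partial(\alpha-\beta)\wedge\bar\partial(\alpha-\beta).
$$
On $\{-2\le\alpha-\beta\le-1\}$ the fraction is bounded below by a positive constant, and $\Phi\ge q\beta-2q'$. Everywhere, $\Phi\le q'\alpha+(q-q')\log2$. The assertion is therefore Hörmander's estimate ([Hör], [Dem 3]) with weight $\Phi$ for the form $f\,\bar\partial[\vartheta(\alpha-\beta)]$.

In general, apply this on pseudoconvex domains $\Omega\Subset D$ to decreasing regularizations of $\alpha$ and $\beta$. Pass to the limit by Montel's theorem, using Fatou's lemma on the left and domination by $|f|^2e^{-q\beta}$ on the right. Then let $\Omega\uparrow D$. ∎

In Lemmas 4–7 we fix a pseudoconvex domain $D\subset B(0,1/4)$ with thick complement and $0\in\partial D$, and a sequence $D\ni p_j\to0$. Unless stated otherwise, constants $C$ depend only on $n$, $D$ and the data in (T).

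We have $\log|z-p_j|\le g_D(z,p_j)<0$. After passing to a subsequence, $2n\,g_D(\cdot,p_j)$ converges in $L^1_{\rm loc}(D)$ to a psh function $u$ with
$$
2n\log|z|\le u\le0.\tag{3}
$$
Exhaust $D$ by hyperconvex domains $\Omega_j\Subset D$ containing $p_j$, and put $u_j:=2n\,g_{\Omega_j}(\cdot,p_j)$. Extend $u_j$ and $u$ by zero to $\mathbb C^n$. Since $g_\Omega\downarrow g_D$ as $\Omega\uparrow D$, taking the $\Omega_j$ large enough and passing to a further subsequence gives $u_j\to u$ in $L^1_{\rm loc}(D)$ and almost everywhere in $\mathbb C^n$. We still have $u_j\ge2n\log|z-p_j|$ on $D$. By the Hartogs lemma,
$$
\text{every compact subset of }\{u<-t\}\text{ lies in }\{u_j<-t\}\text{ for large }j.\tag{4}
$$

Fix $A>2+\sup_{\mathbb B}(|h|+|\nabla h|)$. Call a ball $B(a,r)$ *admissible* if
$$
|a|\le\tfrac12,\qquad\delta(a)\le r\le\tfrac14,\qquad|h(a)|>Ar.
$$

**Lemma 4.** *Let $H$ and $I$ be as in Lemma 1, with $\Omega\subset D$, and extend $H$ by zero. If $B(a,r)$ is admissible and $0<\rho\le r/2$, then*
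$$
M(H;\partial B(a,\rho))^2\le C\log\frac r\rho\,\Big(\log\frac1\rho\Big)^{n-1}I.\tag{5}
$$
*If $B(a,r)$ is admissible and $|a|\ge2r$, then*
$$
M(|u|;B(a,r))\le C\Big(\log\frac1r\Big)^{n/(n+1)}.\tag{6}
$$

*Proof.* Either $B(a,r)$ misses $D$, or its closure contains a point $b\in\partial D$, and then $|h(b)|>2r$. By mollification, (T) applies to $H$. Use it on $B(b,2r)$, and then use Lemma 1 with all $\psi_i$ equal to $\frac12\log(|z-a|^2+r^2)$. In both cases we get
$$
M(H^2;B(a,r))\le Cr^{2-2n}\int_{B(a,3r)}|\nabla H|^2\le C\Big(\log\frac1r\Big)^{n-1}I.\tag{7}
$$

Put $m(s):=M(H;\partial B(a,s))$. By (7), there is $s_0\in[r/2,r]$ with $m(s_0)^2\le C(\log\frac1r)^{n-1}I$. Now take all $\psi_i$ equal to $\max\{\log|z-a|,\log\rho\}$. On $\{|z-a|>\rho\}$, the form $(dd^c\psi_i)^{n-1}$ is the average of the currents of integration over the complex lines through $a$. Hence Lemma 1 gives
$$
\int_\rho^r s\,m'(s)^2\,ds\le C\Big(\log\frac1\rho\Big)^{n-1}I.
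$$
Estimating $|m(\rho)-m(s_0)|$ by the Cauchy–Schwarz inequality proves (5).

For (6), put $t:=2n\log\frac1r$ and apply (7) to $w=0$, $w'=\max\{u_j/t,-1\}$. Here $I\le(2n/t)^n$. By (3), $|u|\le t$ on $B(a,r)$. Letting $\varepsilon\to0$ and $j\to\infty$, we obtain $M(|u|^{n+1};B(a,r))\le Ct^n$. ∎

**Lemma 5.** *For all $t,L\ge1$ there is a psh function $v\le0$ on $D$ such that $\int_D|v|\le CL^{-1/n}$ and*
$$
\int_{\{u<-t,\ \delta<e^{-Lt}\}}|f|^2\le Ce^{-2t}\int_D|f|^2e^{-v},\qquad f\in\mathcal O(D).
$$

*Proof.* Put $\rho(a):=e^{-6t}\delta(a)$ and $B_a:=\bar B(a,\rho(a))$. The region of integration is covered by the three sets
$$
\begin{aligned}
X_1&:=\{a\in D:\ u(a)<-t,\ \max\nolimits_{B_a}u\ge-t/2\},\\
X_2&:=\{a\in D:\ \delta(a)<e^{-Lt},\ |h(a)|\le A\delta(a)\},\\
X_3&:=\{a\in D:\ \delta(a)<e^{-Lt},\ |h(a)|>A\delta(a),\ \max\nolimits_{B_a}u<-t/2\}.
\end{aligned}
$$
We show that $\int_{X_1}|f|^2\le Ce^{-2t}\|f\|^2$, and we construct $v$ with $v\le-2t$ on $X_2\cup X_3$.

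Let $a\in X_1$. The function $m(s):=\max_{\bar B(a,e^s\rho(a))}u$ is convex, increasing and nonpositive on $[0,6t)$, and $m(0)\ge-t/2$. Thus $m(3)-m(0)\le1/4$. So $4(u-m(3))$ is nonpositive on $B(a,20\rho(a))$, is at least $-1$ somewhere in $B_a$, and is at most $-2t$ on $\{u<-t\}$. For psh functions $\psi\le0$ on $\mathbb B$ with $\psi(0)\ge-1$, the integrals $\int_{B(0,1/2)}e^{-\psi}$ are uniformly bounded ([Hör], Theorem 4.4.5). Consequently,
$$
\operatorname{vol}\big(\{u<-t\}\cap B(a,5\rho(a))\big)\le Ce^{-2t}\operatorname{vol}(B_a).
$$
By Vitali's lemma, choose disjoint balls $B_{a_i}$, $a_i\in X_1$, whose fivefold enlargements cover $X_1$. For $z\in B_{a_i}$, the mean value inequality bounds $|f|^2$ on $B(a_i,5\rho(a_i))$ by $C\,M(|f|^2;B(z,\delta(z)/2))$. Summing and using Fubini's theorem, we get
$$
\int_{X_1}|f|^2\le Ce^{-2t}\int_DM\big(|f|^2;B(z,\delta(z)/2)\big)\le Ce^{-2t}\|f\|^2.
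$$

On $X_2$, the negative psh function $\frac2L\log(|h|/A)$ is at most $-2t$.

The set $X_3$ is open; we may assume it is nonempty. Let $Q\subset X_3$ be compact and nonempty. Then $E:=\bigcup_{a\in Q}B_a$ is a compact subset of $\{u<-t/2\}$. By (4) and (1), we can fix $\Omega=\Omega_j$ with $\operatorname{Cap}(E,\Omega)\le(4n/t)^n$.

Start with $E_0:=\emptyset$ and $w_0:=0$. As long as there is a point $a_i\in Q$ with $w_{i-1}(a_i)>-1/2$, choose one and put
$$
E_i:=E_{i-1}\cup B_{a_i},\qquad w_i:=\omega(E_i,\Omega),\qquad\lambda_i:=\frac{t}{\log(1/\rho(a_i))}\le\frac1L.
$$
On $\partial B_{a_i}$ we have $w_i=-1$, while the mean of $w_{i-1}$ exceeds $-1/2$. Hence $H:=(w_{i-1}-w_i-\frac14)_+^{(n+1)/2}$ has mean at least $2^{-n-1}$ there. The ball $B(a_i,\delta(a_i))$ is admissible, so (5) and (2) give
$$
\lambda_i^{n-1}\le Ct^n\big(\operatorname{Cap}(E_i,\Omega)-\operatorname{Cap}(E_{i-1},\Omega)\big).
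$$
Thus $\sum\lambda_i^{n-1}\le C$. The $\lambda_i$ are bounded away from zero because $Q$ is compact, so the process stops, say after $l$ steps. Then
$$
w_l\le-\tfrac12\ \text{ on }Q,\qquad\sum_{i=1}^l\lambda_i^n\le\frac CL.
$$

As $k\to\infty$, vanishing to order $\lceil k\lambda_i\rceil$ at each $a_i$ imposes $(1+o(1))k^n\sum\lambda_i^n/n!$ linear conditions. For large $k$ there is therefore a polynomial $P\not\equiv0$ of degree at most $CkL^{-1/n}$ satisfying them. Normalize it by $\sup_{B(0,2)}|P|=1$, and put $\ell_Q:=\frac1k\log|P|$. Compactness of normalized psh functions of logarithmic growth gives
$$
\int_{\mathbb B}|\ell_Q|\le C\,\frac{\deg P}{k}\le CL^{-1/n}.
$$
By the Schwarz lemma, $\ell_Q\le\lambda_i\log\rho(a_i)=-t$ on $B_{a_i}$. Hence $\ell_Q\le tw_l$ on $\Omega$, and so $\ell_Q\le-t/2$ on $Q$.

Let $Q$ exhaust $X_3$, and let $\ell$ be a subsequential $L^1_{\rm loc}$ limit of the $\ell_Q$. Then $v:=4\ell+\frac2L\log(|h|/A)$ has the required properties. ∎

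We now bring in analytic curves. Let $F:(\mathbb C^n,0)\to(\mathbb C^n,0)$ be a holomorphic germ with an isolated zero of multiplicity $\deg F$. After multiplication by a large constant, $F$ maps a small neighborhood $W\subset\mathbb B$ of $0$ properly onto $\mathbb B$, with $F^{-1}(0)=\{0\}$. We then call $F$ *normalized*. The measure
$$
\sigma_t^F:=(dd^c\max\{\log|F|,-t\})^n,\qquad t>0,
$$
is the pull-back of the invariant probability measure on the sphere of radius $e^{-t}$. Its mass is $\deg F$.

**Lemma 6.** *Assume that $0$ is not a puncture of $D$, and let $F$ be a germ as above. Then there are a normalized germ $G$, with $\deg G=\deg F$ and $|G|=O(|F|)$ at $0$, and numbers $\tau_l\to\infty$ such that*
$$
\lim_{l\to\infty}\lim_{j\to\infty}\int\min\{1,|u_j|/\tau_l\}\,d\sigma^G_{\tau_l}=0.
$$

*Proof.* Choose $N\ge2$ with $|z|^N=o(|F(z)|)$, and put
$$
\Pi(z):=z_1^Nh(z),\qquad\Theta_\xi(z):=z+\Pi(z)\xi,\qquad\xi\in\mathbb B.
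$$
Normalize $F$ with $W$ so small that all $\Theta_\xi$ map $W$ injectively into $\mathbb B$ and satisfy $|\Theta_\xi(z)-z|\le|z|/2$ there. We shall take $G=F\circ\Theta_\xi^{-1}$ for a suitable $\xi$. The choice of $N$ ensures that $|G|=O(|F|)$. Write $u^\xi:=u\circ\Theta_\xi$ and $u_j^\xi:=u_j\circ\Theta_\xi$.

For almost every unit vector $y$, the germ at $0$ of $F^{-1}(\mathbb Cy)$ is reduced and has no branch in $\{\Pi=0\}$. Each branch has an injective parametrization $\gamma$ with $F(\gamma(\zeta))=\zeta^ky$, and the exponents $k$ add up to $\deg F$. We claim that for almost every $(y,\xi)$ and every branch,
$$
M\big(|u^\xi\circ\gamma|;\triangle(0,r)\big)=o\big(\log\tfrac1r\big),\qquad r\to0.\tag{8}
$$

The claim implies the lemma. Indeed, fix $\xi$ such that (8) holds for almost every $y$. Decomposing $\sigma^F_t$ along the curves $F^{-1}(\mathbb Cy)$ and using dominated convergence in $y$, we get
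$$
\int_l^{l+1}\!\int\min\{1,|u^\xi|/t\}\,d\sigma_t^F\,dt\to0,\qquad l\to\infty.
$$
For almost every $t$, we have $u_j^\xi\to u^\xi$ almost everywhere with respect to $\sigma_t^F$. So we can choose suitable $\tau_l\in[l,l+1]$.

To prove the claim, we first bound Riesz masses along the curves. Fix $s>0$ so large that $W\cap\{u_j^\xi\le-s\}$ is compact for all $\xi$ and all large $j$. For $\eta\in\{1,\frac12,\frac13,\dots\}$ put $V_j:=u_j^\xi+s-\eta\log|F|$ on $W$. On $W\cap\Theta_\xi^{-1}(\Omega_j)$, the psh functions $\max\{u^\xi_j+s,\eta\log|F|\}$ and $u_j^\xi+s$ agree outside a compact set. By Stokes' theorem,
$$
\eta^{n-1}\int_{\{V_j<0\}}dd^cu_j^\xi\wedge(dd^c\log|F|)^{n-1}\le(2n)^n.
$$
This integral is the average over $y$ of the Riesz mass of $u_j^\xi$ on $F^{-1}(\mathbb Cy)\cap\{V_j<0\}$. By Fatou's lemma, for almost every $(y,\xi)$ these masses are bounded along a subsequence. For almost every $(y,\xi)$ we also have $u_j^\xi\to u^\xi$ almost everywhere on the curve.

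Fix such a pair and a branch $\gamma$. The Laplacian of $U_j:=\min\{V_j+1,0\}\circ\gamma$ is at most the Laplacian of $u_j^\xi\circ\gamma$ restricted to $\{V_j\circ\gamma<0\}$. Since $|U_j|\le2n\big|\log|\Theta_\xi\circ\gamma-p_j|\big|$, the $U_j$ are bounded in $L^2$ near $0$. They therefore converge in $L^1$ to
$$
U:=\min\{u^\xi\circ\gamma+s+1-\eta k\log|\zeta|,\,0\}.
$$
So $\Delta U$ is bounded above by a finite measure, and $U$ is almost everywhere a difference of subharmonic functions near $0$. Let $\alpha$ be the difference of their Lelong numbers at $0$. The Riesz representation gives
$$
M\big(\big|U-\alpha\log|\cdot|\big|;\triangle(\zeta,r)\big)=o\big(\log\tfrac1r\big),\qquad(\zeta,r)\to(0,0),\tag{9}
$$
because the remaining Riesz masses in $\triangle(0,\rho)$ tend to $0$ with $\rho$.

Next we show that $\alpha=0$ for almost every $\xi$. Fix $\gamma$ and an integer $N'>1+\operatorname{ord}_0(\Pi\circ\gamma)$. Since $0$ is not a puncture, there are $\zeta_i\to0$ with $\delta(\gamma(\zeta_i))<|\zeta_i|^{N'}$. Put
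$$
a_i:=\gamma(\zeta_i),\qquad r_i:=3|\Pi(a_i)|,\qquad\triangle_i:=\triangle(\zeta_i,|\zeta_i|^{N'}).
$$
Then $|\zeta_i|^{N'}=o(r_i)$, $r_i=o(|h(a_i)|)$ and $r_i=o(|a_i|)$. Hence (6) applies to $B(a_i,r_i)$ for large $i$. For $\zeta\in\triangle_i$, the map $\xi\mapsto\Theta_\xi(\gamma(\zeta))$ sends $\mathbb B$ affinely onto a ball of radius $(\frac13+o(1))r_i$ inside $B(a_i,r_i)$. Therefore
$$
\int_{\xi\in\mathbb B}M(|u^\xi\circ\gamma|;\triangle_i)\le C\,M(|u|;B(a_i,r_i))=o\big(\log\tfrac1{|\zeta_i|}\big).
$$
By Fatou's lemma, $\liminf_iM(|u^\xi\circ\gamma|;\triangle_i)/\log\frac1{|\zeta_i|}=0$ for almost every $\xi$. Since $|U|\le|u^\xi\circ\gamma|$, applying (9) on $\triangle_i$ forces $\alpha=0$.

Finally, $|u^\xi\circ\gamma|\le|U|+s+1+\eta k\log\frac1{|\zeta|}$. Apply (9) on $\triangle(0,r)$ and let $\eta\to0$ to obtain (8). ∎

**Lemma 7.** *Assume that $0$ is not a puncture of $D$. Let $F$ be a germ as above and $c>0$. For large $t$ put $Y(t):=\{u<-t\}\cap\{c\log|F|<-t\}$. Then $x:=\liminf_{t\to\infty}t^n\operatorname{Cap}(Y(t),\mathbb B)$ satisfies*
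$$
x+\theta x^2\le c^n\deg F,
$$
*where $\theta>0$ depends only on $n$.*

*Proof.* By (3), $Y(t)$ is well defined for large $t$. Take $G:W\to\mathbb B$ and $\tau=\tau_l$ from Lemma 6. There is a constant $c'$, independent of $l$, such that for $t:=c\tau+c'$ and large $l$,
$$
Y(t)\subset E':=\{\log|G|\le-\tau\}.
$$
The extremal function of $E'$ in $W$ is $b:=\max\{\tau^{-1}\log|G|,-1\}$, and $(dd^cb)^n=\tau^{-n}\sigma^G_\tau$. Let $E\subset Y(t)$ be a finite union of closed balls. Put $a:=\omega(E,W)$, $S:=\sum_{k=0}^{n-1}(dd^ca)^k\wedge(dd^cb)^{n-1-k}$, and
$$
H_j:=\big(\min\{1,|u_j|/t\}-\tfrac12\big)_+^{(n+1)/2}.
$$
For large $l$ and then large $j$, the function $H_j$ has compact support in $W\cap\Omega_j$. By (4), it equals $2^{-(n+1)/2}$ on $E$. Lemma 1 gives $\int dH_j\wedge d^cH_j\wedge S\le C_nt^{-n}$. By the Cauchy–Schwarz inequality and (2),
$$
\begin{aligned}
2^{-(n+1)/2}\operatorname{Cap}(E,W)-\tau^{-n}\int H_j\,d\sigma_\tau^G
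&=-\int dH_j\wedge d^c(a-b)\wedge S\\
&\le(C_nt^{-n})^{1/2}\big(\tau^{-n}\deg F-\operatorname{Cap}(E,W)\big)^{1/2}.
\end{aligned}
$$
Let $j\to\infty$, let $E$ exhaust $Y(t)$, multiply by $t^n$, and let $l\to\infty$. The integral of $H_j$ disappears in the limit by Lemma 6. Thus $x':=\liminf_lt^n\operatorname{Cap}(Y(t),W)$ satisfies $\theta x'^2\le c^n\deg F-x'$ with $\theta=\theta(n)>0$. Since $W\subset\mathbb B$, we have $x\le x'$. ∎

We can now prove the characterization.

**Theorem 8.** *Let $D\subset\mathbb C^n$ be a bounded pseudoconvex domain with thick complement. The following conditions are equivalent:*

(i) *$D$ is Bergman complete;*

(ii) *$D$ has no punctures;*

(iii) *(K) holds at every boundary point.*

*More precisely, (K) holds at each boundary point that is not a puncture.*

*Proof.* The implication (iii) $\Rightarrow$ (i) is Kobayashi's theorem.

For (i) $\Rightarrow$ (ii), let $\gamma$ and $N$ be as in the definition of a puncture. Evaluation at $\gamma(\zeta)$ is a holomorphic function of $\zeta\ne0$ with values in the dual of $L^2_h(D)$. It is nonzero, and its norm is at most $C|\zeta|^{-nN}$. So it equals $\zeta^k\Gamma(\zeta)$, where $k\in\mathbb Z$ and $\Gamma$ is holomorphic near $0$ with $\Gamma(0)\neq0$. The pull-back of the Bergman metric by $\gamma$ has the potential $\log\|\Gamma\|^2$, which is smooth at $0$. Hence the image of a short radius has finite length and tends to $\partial D$, so $D$ is incomplete.

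It remains to prove the last assertion. After a translation and a dilation, assume that $D\subset B(0,1/4)$ and that $0\in\partial D$ is not a puncture. Let $p_j\to0$ be such that the unit functionals
$$
\Lambda_jf:=\frac{f(p_j)}{\sqrt{K_D(p_j)}}
$$
converge weakly to some $\Lambda$. We must show that $\Lambda=0$. Construct $u$ from $(p_j)$ as above.

Say that a psh function $\phi\le0$ on $D$ *annihilates* $\Lambda$ if $\Lambda=0$ on $L^2_h(D,q\phi)$ for every $q>1$. By Corollary 3, this property passes to $L^1_{\rm loc}$ limits.

The function $u$ annihilates $\Lambda$. Indeed, for $f\in L_h^2(D,qu)$, Corollary 3 gives $f_j\in L^2_h(D,2n\,g_D(\cdot,p_j))$ with $\|f_j-f\|\to0$. Necessarily $f_j(p_j)=0$, so $|\Lambda_jf|\le\|f-f_j\|\to0$.

Let $\mathcal K$ be the set of psh functions $\psi$ on $\mathbb B$ such that $2n\log|z|\le\psi\le0$ and $\max\{u,\psi\}$ annihilates $\Lambda$. This set is compact in $L^1_{\rm loc}$, and by (3) it contains $2n\log|z|$. Put
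$$
\kappa(\psi):=\sup_{s>0}s^n\operatorname{Cap}(\{\psi<-s\},\mathbb B)\le(2n)^n.
$$
By the Hartogs lemma, $\kappa$ is lower semicontinuous. Fix $\psi\in\mathcal K$ at which $\kappa$ attains its minimum $\kappa_0$. It suffices to show that $\kappa_0=0$, for then $\psi\equiv0$ and hence $\Lambda=0$.

We use Demailly's approximation theorem [Dem 2] in the following form. Let $m\ge1$, and let $F_1,\dots,F_k$ generate the ideal of germs $f$ at $0$ for which $|f|^2e^{-2m\psi}$ is locally integrable. Then $\psi\le\frac1m\log\sum|F_i|+O(1)$ near $0$. Moreover, every nonzero ideal of germs at $0\in\mathbb C^n$ contains $n$ elements whose moduli have a sum comparable to that of the generators ([Dem 3], Chapter VIII, §10). So there is a holomorphic germ $F^{(m)}$ with values in $\mathbb C^n$ such that, near $0$,
$$
\psi\le\tfrac1m\log|F^{(m)}|+O(1),\qquad|F^{(m)}|^2e^{-2m\psi}\in L^1.\tag{10}
$$
If $F^{(m)}(0)=0$, then this zero is isolated, and
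$$
m^{-n}\deg F^{(m)}\le\kappa_0.\tag{11}
$$
To see (11), extend $\frac1m\log|F^{(m)}|$, minus a constant, from a neighborhood of $0$ to a negative psh function $\chi$ on $\mathbb B$, by gluing with a large multiple of $\log|z|$ plus a constant. For large $t$, the measure $(dd^c\max\{\chi/t,-1\})^n$ has mass at least $(mt)^{-n}\deg F^{(m)}$ on $\{\psi<-t+O(1)\}$. Now use the definition of capacity and let $t\to\infty$.

Fix $\varepsilon\in(0,1)$, and define $x\ge0$ by $x+\theta x^2=(1-\varepsilon)^{-n}\kappa_0$. For a large number $t_m$ consider
$$
Y_m:=\{u<-t_m\}\cap\big\{\tfrac1m\log|F^{(m)}|<-(1-\varepsilon)t_m\big\},\qquad Z_m:=\{u<-t_m,\ \psi<-t_m\}.
$$
We can choose $t_m\ge m$ so that
$$
t_m^n\operatorname{Cap}(Y_m,\mathbb B)\le x+\tfrac1m,\qquad\operatorname{vol}(Z_m\setminus Y_m)\le e^{-m\varepsilon t_m}.\tag{12}
$$
The first inequality holds for arbitrarily large $t_m$ by Lemma 7 and (11); if $F^{(m)}(0)\ne0$, then $Y_m$ is empty for large $t_m$. The second holds for all large $t_m$ by (10), because $|F^{(m)}|^2e^{-2m\psi}\ge e^{2m\varepsilon t_m}$ on $Z_m\setminus Y_m$.

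Put $\psi_m:=t_m\,\omega(Y_m,\mathbb B)$. By (3), $\psi_m\ge2n\log|z|$. Along a subsequence, $\psi_m$ converges in $L^1_{\rm loc}$ to a psh function $\psi'$, and $\kappa(\psi')\le x$ by (1) and (12). We claim that $\psi'\in\mathcal K$.

Let $f\in L^2_h(D,q\max\{u,\psi'\})$ with $q>1$, and choose $1<q_3<q_2<q_1<\min\{q,2\}$. Let $v_m$ be given by Lemma 5 for $t=t_m$ and $L=\sqrt m$. Then
$$
\phi_m:=\max\{u,\psi_m\}+v_m\to\max\{u,\psi'\}\quad\text{in }L^1_{\rm loc}(D).
$$
Corollary 3 gives $f_m\to f$ in $L^2_h(D)$ with $\int_D|f_m|^2e^{-q_1\phi_m}=O(1)$. We estimate the integral of $|f_m|^2$ over three sets that cover $Z_m$:

– over $Y_m$ it is $O(e^{-q_1t_m})$, since $\phi_m\le-t_m$ there;

– over $Z_m\cap\{\delta<e^{-\sqrt m\,t_m}\}$ it is $O(e^{-2t_m})$, by Lemma 5;

– over the rest of $Z_m$ it is $O(e^{(2n\sqrt m-m\varepsilon)t_m})$, by (12) and the bound $|f_m|^2\le C\delta^{-2n}\|f_m\|^2$.

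Thus $\int_{Z_m}|f_m|^2=O(e^{-q_1t_m})$. Apply Lemma 2 to $f_m$ with $\alpha=\max\{u,\psi\}$, $\beta\equiv-t_m$ and the exponents $q_3<q_2$. The cut-off function equals $1$ outside $Z_m$ and vanishes where $\alpha\le-t_m-2$. We obtain
$$
\tilde f_m\in L^2_h(D,q_3\max\{u,\psi\}),\qquad\|\tilde f_m-f_m\|^2=O(e^{(q_2-q_1)t_m})\to0.
$$
Since $\psi\in\mathcal K$, we have $\Lambda\tilde f_m=0$. Hence $\Lambda f=0$, which proves the claim.

By minimality, $\kappa_0\le x$, that is,
$$
\kappa_0+\theta\kappa_0^2\le(1-\varepsilon)^{-n}\kappa_0.
$$
Letting $\varepsilon\to0$ gives $\kappa_0=0$. ∎

**Corollary 9.** *A bounded pseudoconvex domain $D\subset\mathbb C^n$ satisfies (K) at every boundary point, and so is Bergman complete, in each of the following cases:*

(a) *$D$ is a Runge domain, that is, the polynomials are dense in $\mathcal O(D)$;*

(b) *$D$ is star-shaped;*

(c) *$D$ is a component of $\{\varrho<0\}$, where $\varrho$ is psh, not necessarily continuous, on a neighborhood of $\bar D$;*

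(d) *$D$ is a component of the interior of a polynomially convex compact set.*

*Proof.* In each case there is $r_0>0$ with the following property: no closed analytic disc centered at a point $b\in\partial D$ and contained in $B(b,r_0)$ has its boundary in $D$.

In case (a), the polynomial hull of a compact subset of $D$ lies in $D$ ([Hör], Theorem 2.7.3). In case (b), contract the disc to the center of the star and apply the continuity principle. In case (c), the maximum principle would give $\varrho(b)<0$. In case (d), small translations of the disc would place $b$ in the interior of the compact set. The last two conclusions are impossible at a boundary point of a component.

This property excludes punctures. It also shows that any $H\in C^\infty_0(D)$ vanishes somewhere on each circle $\{b+e^{is}z:s\in\mathbb R\}$ with $b\in\partial D$ and $|z|<r_0$. By Wirtinger's inequality,
$$
\int_0^{2\pi}H(b+e^{is}z)^2\,ds\le4|z|^2\int_0^{2\pi}|\nabla H(b+e^{is}z)|^2\,ds.
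$$
Integration in $z$ gives (T) with $h\equiv r_0$, so Theorem 8 applies. ∎

**Remark 10.** The last argument proves (T) whenever $D\cap B(b,|h(b)|)$ lies in a set $\{\varrho_b<0\}$, where $\varrho_b$ is psh on that ball and $\varrho_b(b)=0$. For a bounded pseudoconvex Reinhardt domain, take $h=cz_1\cdots z_n$ with $c>0$ small, and let $\varrho_b$ come from a supporting hyperplane of the logarithmic image. So Theorem 8 covers all the domains of [Zwo 1].

The power lower bound in the definition of a puncture is essential. The Reinhardt domain $\{0<|z_1|<1,\ |z_2|<e^{-1/|z_1|}\}$ contains a punctured disc centered at the boundary point $0$, but it has no punctures and is Bergman complete.

The thickness assumption cannot be dropped, although the proof of (i) $\Rightarrow$ (ii) does not use it. The product of a polydisc with the plane domain of [Zwo 2] satisfies (i) but not (iii). The product of a polydisc with a Bergman incomplete Zalcman domain (see [Juc]) satisfies (ii) but not (i). Theorem 8 does not settle Kobayashi's problem for domains without thick complement.
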